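\documentclass[10pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tc}{\tilde{c}}
\newcommand{\uS}{\underline{S}}
\newcommand{\sh}{\sqrt{\hbar}}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\LARGE Global regularity of optimal transportation with Coulomb cost\\[1mm]
and the survival of spin in the strong-interaction limit\\[2mm]
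of density functional theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.2in}
\noindent
{\bf Abstract.} The Hohenberg-Kohn functional has been conjectured to depend on the spin state only through exponentially small terms when the electron interaction is strong. We show that in three dimensions this fails for every positive two-electron density which has finite kinetic energy and second moment and is smooth off a finite set. As the coupling constant tends to infinity, the singlet-triplet gap at fixed density converges to a strictly positive limit. We identify this limit as the least Dirichlet energy of an odd sphere-valued map on the graph of the optimal transport map. Behind the effect is a global regularity theorem: the optimal map for the Coulomb cost is a homeomorphism of the compactified space, and for smooth densities its only singularity is one point which is sent to infinity.

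\tableofcontents

\section{Introduction}

Strongly correlated electrons are the main source of error in density functional theory (DFT), and exact information about them is scarce. Much of what is known comes from the limit in which the density $\rho$ is held fixed and the electron repulsion is multiplied by a large coupling constant $\lambda$. Equivalently, $\hbar=\lambda^{-1/2}$ tends to zero. The Hohenberg-Kohn functional then turns into an optimal transport problem with Coulomb cost \cite{Se99, BDG12, CFK13}. For two electrons this was proved by Cotar, Friesecke and Kl\"uppelberg \cite{CFK13}, who also showed that the position of one electron determines that of the other through a unique optimal map, $y=T(x)$. They asked for the higher order corrections to the limit.

The limit itself has since been established for any number of electrons \cite{BD17, CFK18, Le18}. The first correction, of order $\hbar$, was derived formally in \cite{GVS09} and studied rigorously in \cite{CDS21}. Neither term depends on spin. Since spin states and magnetism are central to strongly correlated systems, one wants to know at which order spin does enter. The prediction of \cite{GVS09, GSV09} is that electrons can be exchanged only by tunnelling, so that spin effects are of order $e^{-{\rm const}\sqrt{\lambda}}$. This was confirmed numerically for two electrons on a line \cite{Gr17}; see also the review \cite{FGG22}.

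The question turns out to be tied to a second one, the regularity of $T$. On a line, $T$ jumps, and its graph consists of two branches between which the electrons must tunnel. In higher dimensions the best result known to us is the partial regularity theorem of Friesecke and Ried \cite{FR25}. It gives regularity outside a closed null set, and so leaves room for jumps across surfaces.

In this paper we prove
\\[1mm]
(i) that for positive densities in dimension $d\ge2$ there are no jumps: under a mild decay condition, $T$ is a homeomorphism of $\R^d\cup\{\infty\}$, and is as smooth as $\rho$ allows away from the single point $T(\infty)$ (Theorem \ref{T:reg});
\\[1mm]
(ii) that in three dimensions the triplet and singlet functionals satisfy
\begin{equation}\label{intro}
 F^{1}_\hbar[\rho]-F^{0}_\hbar[\rho]=\hbar^2\,\kappa[\rho]+o(\hbar^2),\qquad 0<\kappa[\rho]<\infty,
\end{equation}
where $\kappa[\rho]$ is given by a harmonic map problem on the graph of $T$ (Theorem \ref{T:spin}). In terms of the coupling constant, the gap does not tend to zero at all. It tends to $\kappa[\rho]$;
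\\[1mm]
(iii) that the gap remains of exact order $\hbar^2$ if ensembles are admitted, whereas for fully spin-polarized wave functions it is of strictly larger order, for a topological reason.
\\[1mm]
No symmetry of $\rho$ is assumed, and there is no hypothesis on $T$ or on a potential. The ground state densities of He and of H$_2$ at any bond length are covered. Like the limit theorem of \cite{CFK13}, our results concern two electrons. We do not treat larger systems, for which an optimal map need not exist \cite{OA26}.

The mechanism is that by (i) the graph of $T$ is connected, so the electrons can change places without leaving the set of optimal configurations. In a rotationally symmetric trap this is the familiar rotation of a Wigner molecule (cf. \cite{Ta93}). At fixed density such a motion is always available. The difficulty is that (\ref{intro}) concerns the third term of an expansion. We therefore do not expand either functional, but compare triplet states directly with the exact singlet minimizer. The main task is to show that this minimizer has no bottlenecks, across which a sign could change cheaply. For this we prove a quantum version of cyclical monotonicity, and from it a regularity estimate valid down to the length scale $\sh$.

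Several tools are borrowed. Power costs, including the Coulomb cost, are known to satisfy the condition of Ma, Trudinger and Wang away from the diagonal \cite{MTW05, TW09a}. For (i) we use Loeper's maximum principle and volume comparison \cite{Lo09, Lo11, KM10}; what has to be added is the treatment of the point at infinity. Approximate potentials are built by the chain construction of Rockafellar and R\"uschendorf \cite{Ru96}; compare \cite{BGN22} for entropic transport. The regularity estimate follows the harmonic approximation strategy of Goldman and Otto \cite{GO20}, which was extended to almost minimizers in \cite{OPR21} and to entropic plans by Gvalani and Koch. The upper bound uses an equivariant form of the projection argument of \cite{HKL86}.

Section 2 introduces the functionals. Section 3 contains the regularity theorem. In Section 4 we define $\kappa[\rho]$ and reduce it to a one-dimensional problem for radial densities. Section 5 is devoted to (ii) and (iii).

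\section{Density functional theory with prescribed spin}

\subsection{Singlet and triplet functionals}

Let $\rho$ be a two-electron density, and let $\mu=\rho/2$. We use the same letter for a measure and its density. The spin space of two electrons splits into a one-dimensional singlet space and a three-dimensional triplet space. By the Pauli principle, a singlet is a symmetric function $\Psi:\R^6\to\C$, and a triplet is a function $\Psi:\R^6\to\C^3$ with $\Psi(y,x)=-\Psi(x,y)$.

\begin{defn}
A function $\Psi\in H^1(\R^6;\calH)$ with values in a separable real Hilbert space $\calH$ is called {\em admissible} if both marginals of $|\Psi|^2$ are equal to $\mu$.
\end{defn}

The constrained search of Levy and Lieb \cite{Li83} consists in minimizing
\begin{equation}\label{energy}
 \int_{\R^6}\Big(\frac{\hbar^2}{2}|\nabla\Psi|^2+c(x,y)\,|\Psi|^2\Big)dx\,dy,\qquad c(x,y)=\frac1{|x-y|},
\end{equation}
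over admissible $\Psi$. We denote the infimum by
\begin{itemize}
\item $F^0_\hbar[\rho]$ for symmetric $\Psi$ with values in $\C$ (singlets);
\item $F^1_\hbar[\rho]$ for antisymmetric $\Psi$ with values in $\C^3$ (triplets);
\item $F^{\uparrow\uparrow}_\hbar[\rho]$ for antisymmetric $\Psi$ with values in $\C$ (fully polarized states);
\item $F^{ens}_\hbar[\rho]$ for antisymmetric $\Psi$ with values in $\ell^2$ (ensembles of triplets, or of polarized states).
\end{itemize}
Replacing $\Psi$ by $|\Psi|$ does not raise the energy. Hence $F^0_\hbar$ is the Hohenberg-Kohn functional, and $F^0_\hbar\le F^{ens}_\hbar\le F^1_\hbar\le F^{\uparrow\uparrow}_\hbar$. The functionals with $\hbar=1$ and coupling constant $\lambda$ are $\lambda F_{\lambda^{-1/2}}$.

In Sections 4 and 5 we assume:
\begin{itemize}
\item[(H)] $\rho$ is continuous and positive on $\R^3$ and $C^\infty$ outside a finite set $Z$, with $\int\rho=2$, $\int|x|^2\rho<\infty$ and $\sqrt\rho\in H^1(\R^3)$.
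\end{itemize}
The density of a bound two-electron ground state of an atom or molecule satisfies (H), with $Z$ the set of nuclei. Indeed the ground state is positive and decays exponentially, and smoothness is proved in \cite{FHHS02}.

\subsection{The optimal transport limit}

For an absolutely continuous probability measure $\mu=\rho/2$ on $\R^d$, let $E_{OT}[\rho]$ be the minimum of $\int c\,d\gamma$ over probability measures $\gamma$ with both marginals $\mu$. We use the following known facts.
\begin{itemize}
\item[(F1)] The minimizer $\gamma$ is unique and of the form $(id,T)_\#\mu$ \cite{CFK13}.
\item[(F2)] There is a bounded Lipschitz function $u$ with $u(x)=\inf_y\{c(x,y)-u(y)\}$ for all $x$, and $u(x)+u(y)=c(x,y)$ on the support of $\gamma$ \cite{DP15, BCD18}. In particular $E_{OT}[\rho]=2\int u\,d\mu$.
\item[(F3)] If $d=3$ and $\sqrt\rho\in H^1$, then $F^0_\hbar[\rho]\le F^{ens}_\hbar[\rho]\le E_{OT}[\rho]+C\hbar$ for $\hbar\le1$ \cite{Le18}.
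\end{itemize}

\section{Global regularity of the optimal map}

Let $\Rh^d=\R^d\cup\{\infty\}$ be the one-point compactification. This section is devoted to the following result.

\begin{theorem}[global regularity]\label{T:reg}
Let $d\ge2$, and let $\mu$ be a positive continuous probability density on $\R^d$ with $\int|x|^{d-1}d\mu<\infty$.
\begin{itemize}
\item[(a)] After modification on a null set, $T$ extends to a homeomorphism of $\Rh^d$ without fixed points, with $T\circ T=id$.
\item[(b)] $u$ belongs to $C^1(\R^d)$ and has exactly one critical point, its maximum $x_0=T(\infty)$.
\item[(c)] If $x\ne x_0$ and $\mu$ is of class $C^{k,\alpha}$ near $x$ and near $T(x)$, where $k\ge0$ and $0<\alpha<1$, then near $x$ the function $u$ is $C^{k+2,\alpha}$ and $T$ is a $C^{k+1,\alpha}$ diffeomorphism.
\end{itemize}
\end{theorem}

\subsection{The point at infinity}

Let $M=\sup u$. By (F2), $M>0$ and $u(y)\to-M$ as $y\to\infty$. In particular the supremum is attained. We put $u(\infty)=-M$ and $c(x,\infty)=c(\infty,x)=0$ for $x\in\Rh^d$. Then
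$$V_0(x,y):=c(x,y)-u(x)-u(y)$$
is nonnegative and lower semicontinuous on $\Rh^d\times\Rh^d$. Its zero set is compact, symmetric and disjoint from the diagonal. We call $y$ a {\em partner} of $x$ if $V_0(x,y)=0$. Every point has a partner, and the partners of $\infty$ are the maximum points of $u$.

For $x\in\R^d$, the map $y\mapsto\nabla_xc(x,y)=(y-x)/|y-x|^3$ is a homeomorphism from $\Rh^d\setminus\{x\}$ onto the convex set $\R^d$. Its inverse is
$$y_x(p)=x+\frac{p}{|p|^{3/2}},\qquad y_x(0)=\infty.$$

\subsection{A maximum principle}

\begin{lemma}\label{L:max}
Let $x\in\R^d$, $p_0\neq p_1$, $p_t=(1-t)p_0+tp_1$ and $y_t=y_x(p_t)$. For $x'\in\Rh^d\setminus\{x\}$ let $f(t)=c(x',y_t)-c(x,y_t)$ and $m=\min\{f(0),f(1)\}$.
\begin{itemize}
\item[(a)] If $0\notin[p_0,p_1]$, then $f(t)>m$ for $0<t<1$. Moreover there is $\beta>0$ such that $f(t)\ge m+\beta|x'-x|^2$ for $t\in[\frac14,\frac34]$ and all $x'$ close to $x$.
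\item[(b)] If $0\in[p_0,p_1]$ and $x'\in\R^d$, then $f(t)\ge m$ on $[0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
For $v\neq0$ we have $\nabla_y^2c(x,y)[v,v]=a(\nabla_yc(x,y))$, where
$$a(q)=3(q\cdot v)^2|q|^{-1/2}-|v|^2|q|^{3/2},\qquad a(0)=0.$$
Take $|v|=1$. On the hyperplane $q\cdot v=k$ the function $a$ depends only on $s=|q-kv|$, and
\begin{equation}\label{mtw}
 \frac1s\frac{\partial a}{\partial s}=-\frac32\,\frac{2k^2+s^2}{(k^2+s^2)^{5/4}},\qquad
 \frac{\partial^2a}{\partial s^2}=-\frac34\,\frac{4k^4+s^4}{(k^2+s^2)^{9/4}}.
\end{equation}
Thus $a$ is strictly concave on each such hyperplane, and $\nabla^2a(q)$ is negative definite on $v^\perp$ for $q\ne0$.

(a) Let $q=\nabla_yc(x,y_t)=-p_t$ and $q'=\nabla_yc(x',y_t)$, with $q'=0$ if $x'=\infty$. Note that $q'\ne q$. Take $v=\dot y_t$. Differentiating $q$ twice and using $\ddot q=0$ gives $\ddot y_t=-\nabla a(q)$. Hence, wherever $f$ is finite,
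$$f'=(q'-q)\cdot v,\qquad f''=a(q')-a(q)-\nabla a(q)\cdot(q'-q).$$
So $f'=0$ implies $f''<0$, and $f$ has no interior minimum. This is the first assertion.

For $x'$ close to $x$, $|q'-q|$ is comparable to $|x'-x|$, and Taylor expansion gives $f''\le-b+|f'|$ with $b={\rm const}\,|x'-x|^2>0$. If $f'(t)\le0$, it follows that $f'(\tau)\le-b(1-e^{t-\tau})$ for $\tau\ge t$. Thus $f(t)-f(1)\ge{\rm const}\,b$ when $t\le\frac34$. If $f'(t)\ge0$ we argue in the same way towards $0$.

(b) The map $p\mapsto c(x',y_x(p))-c(x,y_x(p))\in(-\infty,\infty]$ is continuous. As $d\ge2$, the segment is a limit of segments which avoid $0$.
\end{proof}

\subsection{Continuity and smoothness}

\begin{proof}[Proof of Theorem \ref{T:reg}]
\step{Step 1. Each $x\in\R^d$ has only one partner.}
Suppose $y_0\ne y_1$ are partners of $x$, and join them as in Lemma \ref{L:max}. Then $u(x')-u(x)\le m\le f(t)$ for all $x'\in\R^d\setminus\{x\}$. So $x$ minimizes $c(\cdot,y_t)-u$, and by (F2) every finite $y_t$ is a partner of $x$. Passing to a subsegment we may assume $0\notin[p_0,p_1]$. Now
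$$V_0(x',y_t)=f(t)-u(x')+u(x)\ge f(t)-m .$$
By Lemma \ref{L:max}(a), $x$ is the only partner of $y_t$ for $t\in[\frac14,\frac34]$. Let $|y-y_t|\le\eps$ for such a $t$, and let $x'$ be a partner of $y$. By compactness $x'$ is close to $x$ when $\eps$ is small, and then
$$\beta|x'-x|^2\le V_0(x',y_t)+V_0(x,y)=c(x',y_t)+c(x,y)-c(x',y)-c(x,y_t)\le C\eps|x'-x|.$$
Hence $\gamma$ couples the $\eps$-neighbourhood of an arc to a subset of a ball of radius $C\eps$. Comparing masses gives $\eps^{d-1}\le C\eps^d$, which is false for small $\eps$.

\step{Step 2. The point $\infty$ has only one partner.}
Suppose $u(z_0)=u(z_1)=M$ with $z_0\ne z_1$. Let $z_t=(1-t)z_0+tz_1$, let $|x-z_t|\le\eps$ for some $t\in[\frac14,\frac34]$, and let $y\in\R^d$ be a partner of $x$. From $c(x,y)-u(x)\le c(z_i,y)-M$ we get $|x-y|\ge|z_i-y|$ for $i=0,1$. Therefore
$$\tfrac3{16}|z_0-z_1|^2\le|x-y|^2-|z_t-y|^2\le2\eps|x-y|.$$
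Comparing masses gives $\eps^{d-1}\le C\mu(\{|y|\ge1/(C\eps)\})$. By the moment condition the right hand side is $o(\eps^{d-1})$, a contradiction.

\step{Step 3. Proof of (a) and (b).}
The zero set of $V_0$ is thus a compact symmetric graph which misses the diagonal and carries $\gamma$. This proves (a). Wherever $u$ is differentiable, $\nabla u(x)=\nabla_xc(x,T(x))$. The right hand side is continuous on $\R^d$ and vanishes only at $x_0$. This proves (b).

\step{Step 4. Proof of (c).}
We use the interior regularity theorem of \cite{MTW05, TW09b, LTW10}. It concerns a smooth cost for which $\nabla_xc(x,\cdot)$ and $\nabla_yc(\cdot,y)$ are diffeomorphisms onto their images and the strict Ma-Trudinger-Wang condition holds. It states that the potential for the transport between $C^{0,\alpha}$ densities, bounded away from $0$ and $\infty$ on bounded domains $O$ and $O'$, belongs to $C^{2,\alpha}_{loc}(O)$, provided $\nabla_xc(x,O')$ is convex for all $x\in O$.

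We take for $O'$ a small ball around $T(x)$, and $O=T(O')$. By (a), $O$ is a small neighbourhood of $x$. So the cost is smooth on a product of small balls containing $O\times O'$, and images of these balls under the above maps are convex. The strict Ma-Trudinger-Wang condition is the negative definiteness noted after (\ref{mtw}). Hence $u\in C^{2,\alpha}$ and $T\in C^{1,\alpha}$ near $x$, and likewise near $T(x)$. Since $T\circ T=id$, $DT$ is invertible. The Monge-Amp\`ere equation for $u$ is then uniformly elliptic, and Schauder theory gives the cases $k\ge1$.
\end{proof}

\section{The spin functional; explicit example}

From now on $d=3$ and (H) holds. Let $\Sigma=\{(x,T(x)):x\in\R^3\setminus\{x_0\}\}$ be the support of $\gamma$, and let
$$\Omega=\R^3\setminus\big(\{x_0\}\cup Z\cup T(Z)\big).$$
The set $\Omega$ is connected and simply connected, and by Theorem \ref{T:reg}, $T$ is a smooth diffeomorphism of $\Omega$. We identify $\Omega$ with the corresponding part of $\Sigma$, a smooth submanifold of $\R^6$ with tangential gradient $\nabla_\Sigma$. On it $T$ acts as the exchange $(x,y)\mapsto(y,x)$, an isometry which preserves $\gamma$. For $\Phi\in H^1_{loc}(\Omega;\R^n)$ put
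$$\calI[\Phi]=\frac12\int|\nabla_\Sigma\Phi|^2d\gamma=\frac14\sum_{k=1}^n\int_{\R^3}\nabla\Phi^k\cdot\big(I+DT^{\top}DT\big)^{-1}\nabla\Phi^k\;\rho\,dx.$$

\begin{defn}
We call $\Phi$ {\em odd} if $\Phi\circ T=-\Phi$. With $S^5$ the unit sphere of the triplet space $\C^3=\R^6$, we set
$$\kappa[\rho]=\inf\big\{\calI[\Phi]\,:\,\Phi\in H^1_{loc}(\Omega;S^5),\ \Phi\mbox{ odd}\big\}.$$
\end{defn}

The map $\omega(x,y)=(x-y)/|x-y|$ is odd and $|\nabla\omega|=2/|x-y|$, so that $\kappa[\rho]\le2\int|x-y|^{-2}d\gamma<\infty$.

If $\rho$ is radial, then by \cite{CFK13} $T(x)=-g(|x|)\,x/|x|$, where $\mu(|x|<r)=\mu(|x|>g(r))$. Let $\bar r=g(\bar r)$ be the median radius.

\begin{proposition}[radially symmetric densities]
For radial $\rho$, with $r=|x|$,
$$\kappa[\rho]=\inf_{\vartheta(\bar r)=0}\ \int_{|x|<\bar r}\Big(\frac{\vartheta'(r)^2}{2(1+g'(r)^2)}+\frac{\cos^2\vartheta(r)}{r^2+g(r)^2}\Big)\rho(x)\,dx .$$
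\end{proposition}

\begin{proof}
The metric of $\Sigma$ is $(1+g'^2)dr^2$ plus $r^2+g^2$ times that of $S^2$. The regions $r<\bar r$ and $r>\bar r$ contribute equally to $\calI$. For odd $\Phi$ let $m(r)$ be its spherical mean and write $|m|=\sin\vartheta$. Then $\vartheta(\bar r)=0$, and the spherical mean of $|\Phi-m|^2$ is $\cos^2\vartheta$. So the mean of $|\partial_r\Phi|^2$ is at least $\vartheta'^2$. Since the first nonzero eigenvalue of $S^2$ is $2$, the mean of $|\nabla_{S^2}\Phi|^2$ is at least $2\cos^2\vartheta$. Equality holds for $\Phi=(\cos\vartheta\;x/|x|,\sin\vartheta,0,0)$, extended as an odd map.
\end{proof}

The choice $\vartheta=0$ gives the mean energy of a rotor with angular momentum one and moment of inertia $|x|^2+|T(x)|^2$.

\section{Spin dependence in the semiclassical limit}

\begin{theorem}\label{T:spin}
Let $\rho$ satisfy (H). Then the infimum $\kappa[\rho]$ is attained and positive, and
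\begin{itemize}
\item[(a)] $\lim_{\hbar\to0}\hbar^{-2}\big(F^1_\hbar[\rho]-F^0_\hbar[\rho]\big)=\kappa[\rho]$;
\item[(b)] $\liminf_{\hbar\to0}\hbar^{-2}\big(F^{ens}_\hbar[\rho]-F^0_\hbar[\rho]\big)>0$;
\item[(c)] $\lim_{\hbar\to0}\hbar^{-2}\big(F^{\uparrow\uparrow}_\hbar[\rho]-F^0_\hbar[\rho]\big)=\infty$.
\end{itemize}
\end{theorem}

By (a) and (c), the pure state and ensemble functionals of two polarized electrons differ at every such density once the coupling is strong enough.

Sections 5.1--5.4 analyze the singlet minimizer, and Sections 5.5--5.6 complete the proof. Throughout, $\hbar$ is small and constants $C$ do not depend on it.

\subsection{A ground state representation without a potential}

It is convenient to remove the singularity of the cost first. Fix $r_*>0$ with $1/(2r_*)\ge2M+1$. Fix a smooth radial function $\tc$ of $x-y$ with $\tc=c$ for $|x-y|\ge r_*$ and $1/r_*\le\tc\le c$ elsewhere. Let
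$$V(x,y)=\tc(x,y)-u(x)-u(y),\qquad \calE[\Psi]=\int\frac{\hbar^2}2|\nabla\Psi|^2+V|\Psi|^2 .$$
The function $V$ is bounded, Lipschitz and nonnegative. It vanishes exactly on $\Sigma$, and $V\ge1$ for $|x-y|\le2r_*$. By Theorem \ref{T:reg},
\begin{equation}\label{away}
 \inf\{V(x,y):x\in K,\ |y-T(x)|\ge\delta\}>0\quad\mbox{for $\delta>0$ and compact }K\subset\R^3\setminus\{x_0\}.
\end{equation}
For admissible $\Psi$ the energy (\ref{energy}) is at least $E_{OT}[\rho]+\calE[\Psi]$.

Let $e_\hbar$ be the infimum of $\calE$ over all admissible functions. It is attained, because the fixed marginals give compactness in $L^2$. Passing from $\Psi$ to the square root of the symmetrization of $|\Psi|^2$, we find a symmetric minimizer $\psi=\psi_\hbar\ge0$. We write $P=\psi^2$. By (F3), $e_\hbar\le C\hbar$. So every limit point of $P$ is carried by $\Sigma$, that is, $P\to\gamma$ narrowly.

\begin{lemma}\label{L:gs}
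We have $\psi>0$ a.e.\ and $\log\psi\in H^1_{loc}$. For every admissible $\Psi$,
\begin{equation}\label{gs}
 \calE[\Psi]\ge e_\hbar+\frac{\hbar^2}2\calD[\Psi],\qquad \calD[\Psi]:=\int|\nabla\Psi-\Psi\nabla\log\psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Xi=(\sqrt{1-t}\,\psi,\sqrt t\,\Psi)$ with $0<t<1$. By Lagrange's identity,
$$|\nabla\Xi|^2-\big|\nabla|\Xi|\big|^2\ge t(1-t)\,|\psi\nabla\Psi-\Psi\nabla\psi|^2/|\Xi|^2 .$$
Since $|\Xi|$ is admissible, $\calE[|\Xi|]\ge e_\hbar$. Dividing by $t$ and using Fatou's lemma as $t\to0$, we obtain (\ref{gs}) with the integral restricted to $\{\psi>0\}$. The choice $\Psi=\sqrt\mu\otimes\sqrt\mu$ shows that $\nabla\log(\psi+\eps)$ is bounded in $L^2_{loc}$ as $\eps\to0$. Poincar\'e's inequality on large balls gives the first two assertions.
\end{proof}

\subsection{Cyclical monotonicity of the singlet state}

An optimal plan cannot be improved by permuting partners. The next lemma is the quantum version of this fact. For a bounded Lipschitz function $\zeta_k\not\equiv0$ on $\R^6$ put
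$$m_k=\int\zeta_k^2\,dP,\qquad \psi_k=\frac{\zeta_k\psi}{\sqrt{m_k}},\qquad \ell_k=\frac1{m_k}\int|\nabla\zeta_k|^2dP,$$
and let $\mu_k,\nu_k$ be the marginals of $\psi_k^2$. By the Hoffmann-Ostenhof inequality \cite{HO77}, the numbers
$$\delta_k=\|\nabla_x\psi_k\|_2^2-\|\nabla\sqrt{\mu_k}\|_2^2,\qquad \delta_k'=\|\nabla_y\psi_k\|_2^2-\|\nabla\sqrt{\nu_k}\|_2^2$$
are nonnegative.

\begin{lemma}[quantum cyclical monotonicity]\label{L:cyc}
Given $\zeta_1,\dots,\zeta_n$, let $g_k=\sqrt{\mu_{k+1}}\otimes\sqrt{\nu_k}$, where $\mu_{n+1}=\mu_1$. Then
$$\frac{\hbar^2}2\sum_{k=1}^n\big(\calD[g_k]+\delta_k+\delta_k'-\ell_k\big)\le\sum_{k=1}^n\int\tc\,(g_k^2-\psi_k^2).$$
\end{lemma}

\begin{proof}
For small $t>0$ let $\zeta_0=(1-t\sum\zeta_k^2/m_k)^{1/2}$. The function $(\zeta_0\psi,\sqrt t\,g_1,\dots,\sqrt t\,g_n)$ is admissible, so by (\ref{gs})
$$\calE[\zeta_0\psi]+t\sum\calE[g_k]\ge e_\hbar+\frac{\hbar^2}2\Big(\int|\nabla\zeta_0|^2dP+t\sum\calD[g_k]\Big).$$
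The IMS localization formula gives
$$\calE[\zeta_0\psi]+t\sum\calE[\psi_k]= e_\hbar+\frac{\hbar^2}2\Big(\int|\nabla\zeta_0|^2dP+t\sum\ell_k\Big).$$
We subtract. The terms containing $u$ cancel, and the assertion follows.
\end{proof}

\begin{proposition}[approximate potentials]\label{P:pot}
There are functions $\varphi_1,\varphi_2$ on $\R^3$, Lipschitz and semiconcave uniformly in $\hbar$, such that $S(x,y):=\tc(x,y)-\varphi_1(x)-\varphi_2(y)$ is nonnegative and $\uS(X):=\min_{|X'-X|\le\sh}S(X')$ satisfies
\begin{equation}\label{slack}
 \int_A\uS\,dP\le C\hbar\,P\big(\{X:{\rm dist}(X,A)\le\sh\}\big)\qquad\mbox{for all Borel }A\subset\R^6.
\end{equation}
Moreover
\begin{equation}\label{conc}
 P(\{V\ge\delta\})=O(\hbar^k)\qquad\mbox{for all $\delta>0$ and all }k.
\end{equation}
\end{proposition}

\begin{proof}
Take a smooth partition of unity $\sum_i\zeta_i^2=1$ on $\R^6$ with supports of diameter at most $\sh$ and $\sum_i|\nabla\zeta_i|^2\le C/\hbar$. Let $(x_i,y_i)$ be the barycentre of $\psi_i^2$. By Taylor expansion,
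$$\int\tc\,\psi_i^2=\tc(x_i,y_i)+O(\hbar),\qquad\int\tc\;\mu_j\otimes\nu_i=\tc(x_j,y_i)+O(\hbar).$$
Put $\eps_i=C\hbar+\hbar^2\ell_i$ and $d_i(x)=\tc(x,y_i)-\tc(x_i,y_i)+\eps_i$. By Lemma \ref{L:cyc}, $\sum_kd_{i_k}(x_{i_{k+1}})\ge0$ along every closed chain of indices. Fix $i_0$ and define
$$\varphi_1(x)=\inf\big\{d_{i_0}(x_{i_1})+d_{i_1}(x_{i_2})+\dots+d_{i_n}(x)\big\}+{\rm const},\qquad\varphi_2(y)=\inf_x\{\tc(x,y)-\varphi_1(x)\},$$
the first infimum being over all finite chains. It is nonnegative at $x_{i_0}$, hence finite everywhere. We choose the constant so that $\varphi_1(0)=u(0)$. Both functions inherit their bounds from $\tc$. Prolonging a chain gives $\varphi_1\le\varphi_1(x_i)+d_i$, that is, $S(x_i,y_i)\le\eps_i$. So $\uS\le\eps_i$ on the support of $\zeta_i$. Summing $m_i\eps_i$ over the supports which meet $A$ gives (\ref{slack}).

In particular $\int S\,dP\to0$. If $(\bar\varphi_1,\bar\varphi_2)$ is a locally uniform limit point as $\hbar\to0$, then $\bar\varphi_1(x)+\bar\varphi_2(y)\le\tc(x,y)$, with equality on $\Sigma$. Thus $\nabla\bar\varphi_1=\nabla u$ a.e., and $\bar\varphi_1=\bar\varphi_2=u$. For large $|y|$ the point $T(y)$ is near $x_0$, and $(\varphi_2-u)(y)\le(u-\varphi_1)(T(y))$. The same holds with the indices exchanged. Hence $S\ge V-o(1)$ uniformly on $\R^6$. Now (\ref{slack}) yields $P(V\ge\delta)\le C_\delta\hbar\,P(V\ge\delta/2)$, and (\ref{conc}) follows by iteration.
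\end{proof}

\subsection{Regularity down to the quantum scale}

We now work near a fixed point of $\Omega$. Let $B_t$ denote the ball of radius $t$ about $0$. Choose a smooth chart $\xi=\Theta(x)$ onto a neighbourhood of $\overline{B}_{2r_0}$ which carries $\mu$ to Lebesgue measure; for instance, replace $x_1$ by $\int\mu\,dx_1$. For the second electron use the coordinate $\eta=\Theta(T(y))$, which has the same property. Then $\Sigma$ becomes the diagonal, $V$ is smooth, and
$$V(\xi,\eta)=\tfrac12(\xi-\eta)\cdot A(\eta)(\xi-\eta)+O(|\xi-\eta|^3).$$
The matrix $A(\eta)=-\nabla_\xi\nabla_\eta V(\eta,\eta)$ is positive definite, because $V\ge0$ and $\nabla_x\nabla_yc$ and $DT$ are invertible. Taking $r_0$ small, we have $|\xi-\eta|^2\le CV$ and
\begin{equation}\label{twist}
 |\eta-\eta'|\le C|\nabla_\xi V(\xi,\eta)-\nabla_\xi V(\xi,\eta')|,
\end{equation}
and likewise with the variables exchanged. Let $Q$ be the restriction of $P$ to $B_{2r_0}\times B_{2r_0}$. Its marginals are at most Lebesgue measure. By (\ref{away}) and (\ref{conc}), they agree with Lebesgue measure on $B_{r_0}$ up to a mass $O(\hbar^k)$. For $|a|,|b|,r\le r_0/4$ consider the cross
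$$\calC(a,b,r)=\{|\xi-a|<r\}\cup\{|\eta-a-b|<r\}.$$
The energy bound says that the plan has width $\sh$ on average. We need this at every point.

\begin{proposition}\label{P:width}
For each $a\in B_{r_0/4}$ there is $b(a)\in\R^3$ with $|b(a)|\le C\sh\,|\log\hbar|$ such that, for every fixed $R\ge1$ and uniformly in $a$,
$$\int_{\calC(a,b(a),R\sh)}|\xi-\eta+b(a)|\,dQ\le C_R\,\hbar^2 .$$
\end{proposition}

The proof is an iteration for the excess
$$E(r,b)=r^{-3}\int_{\calC(a,b,r)}H_r(\xi-\eta+b)\,dQ,\qquad H_r(z)=\min\{|z|^2,r|z|\}.$$

\begin{lemma}[one step]\label{L:step}
There are $\theta\in(0,\frac1{16})$, $\eps>0$ and $C_1$, depending only on $\rho$ and the chart, with the following property. If
$$E(r,b)\le\sigma^2,\qquad\sigma^2\le\eps r^2,\qquad\hbar+r^2|b|^2\le\eps\sigma^2,$$
then $E(\theta r,b')\le\sigma^2$ for some $b'$ with $|b'-b|\le C_1\sigma$.
\end{lemma}

\begin{proof}
The constants $\theta$ and $C_1$ are fixed in Step 5. Suppose the statement fails along a sequence with $\eps\to0$. We suppress the index and pass to subsequences freely.

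\step{Step 1. Rescaling.}
Put $s=\sigma/r$ and $h=\hbar/r^2+|b|^2$. Then $s\to0$ and $h=o(s^2)$. Replace $(\xi,\eta)$ by $(a+r\xi,a+b+r\eta)$, divide $Q$ by $r^3$, and divide $S$ and $\uS$ by $r^2$. With $\calC_t=\{|\xi|<t\}\cup\{|\eta|<t\}$, the hypothesis and (\ref{slack}) give
\begin{equation}\label{resc}
 \int_{\calC_1}H_1(\xi-\eta)\,dQ\le s^2,\qquad\int_{\calC_1}\uS\,dQ\le Ch .
\end{equation}
The marginals of $Q$ on $B_1$ equal Lebesgue measure up to a mass $O(h)$. Also $\uS(\xi,\eta)=S(\bar\xi,\bar\eta)$ for some $(\bar\xi,\bar\eta)$ within distance $C\sqrt h$ of $(\xi,\eta)$.

The functions $r^{-2}V(a+r\xi,a+b+r\eta)$ and $W_0=r^{-2}V(a+r\xi,a+r\eta)$ have second derivatives which differ by $O(|b|)$. Subtract from the first an affine function, and then a function of $\xi$ of $C^2$ norm $O(|b|)$, so that it vanishes on the diagonal of $B_1\times B_1$. This gives a function $W$ with bounded second derivatives and
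\begin{equation}\label{W}
 W=W_0+O(\sqrt h\,|\xi-\eta|),\qquad\nabla W=\nabla W_0+O(\sqrt h)\qquad\mbox{on }B_1\times B_1.
\end{equation}
We have $S=W-w_1(\xi)-w_2(\eta)$ with uniformly semiconcave $w_1,w_2$. We may assume that $A(a+r\,\cdot)$ converges smoothly to some $A_\infty$.

\step{Step 2. Gradient bounds.}
Let $F=\min\{1,\uS+|\xi-\eta|^2\}$. Suppose $p=\nabla w_2(\eta_0)$ exists, where $|\eta_0|\le\frac34$. Put $t=c_0\min\{|p|,1\}$ with a small constant $c_0$, and suppose $t\ge C_0\sqrt h$ with a large constant $C_0$. We claim that
\begin{equation}\label{Fbig}
 F(\xi,\eta)\ge t^2\quad\mbox{for all $\xi$ and all $\eta$ within distance $t/2$ of }\eta_0-tp/|p|.
\end{equation}
This is clear if $|\xi-\eta|\ge t$. Otherwise (\ref{W}) and semiconcavity give
$$0\le S(\bar\xi,\eta_0)\le S(\bar\xi,\bar\eta)+p\cdot(\bar\eta-\eta_0)+Ct^2\le\uS(\xi,\eta)-\tfrac14|p|t+Ct^2,$$
and (\ref{Fbig}) follows for small $c_0$.

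Let $\bar F(\eta)=1-\int(1-F)\,Q(\xi,\eta)\,d\xi$ on $B_1$, and $\bar F=0$ elsewhere. Then $\int\bar F\le Cs^2$ by (\ref{resc}), and $\bar F\ge t^2$ on the ball in (\ref{Fbig}). This has two consequences. First, $t^5\le Cs^2$, so $\nabla w_2\to0$ uniformly on $B_{3/4}$. Second, let $G_2(\eta)$ be the essential supremum of $|\nabla w_2|$ within distance $C\sqrt h$ of $\eta$. On $B_{2/3}$, $G_2$ is at most $C\sqrt h$ plus $C$ times the Hardy-Littlewood maximal function of $\bar F^{1/2}$. The same holds for $w_1$. Hence
\begin{equation}\label{G}
 \|G_1\|_{L^2(B_{2/3})}+\|G_2\|_{L^2(B_{2/3})}\le Cs .
\end{equation}
On $B_{2/3}\times B_{2/3}$ we have $S\le\uS+C\sqrt h\,(G_1(\xi)+G_2(\eta)+|\xi-\eta|+\sqrt h)$. Therefore
\begin{equation}\label{Ssmall}
 \int_{B_{2/3}\times B_{2/3}}S\,dQ=o(s^2).
\end{equation}

\step{Step 3. Long displacements are negligible.}
Fix a small $\delta>0$, and let $|\xi|<\frac12$ and $|\xi-\eta|\ge\delta$. By (\ref{twist}) and (\ref{W}), $|\nabla_\xi W(\bar\xi,\bar\eta)|\ge|\xi-\eta|/C$. Move $\bar\xi$ by a small multiple of $\delta$ against this gradient. Since $S\ge0$ and $\nabla w_1\to0$, we get $|\xi-\eta|\le C_\delta\,\uS(\xi,\eta)$. The case $|\eta|<\frac12$ is symmetric. By (\ref{resc}),
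\begin{equation}\label{long}
 \int_{\calC_{1/2}\cap\{|\xi-\eta|\ge\delta\}}(1+|\xi-\eta|)\,dQ=o(s^2).
\end{equation}
This remains true if $\delta\to0$ slowly enough. For such $\delta$ let $Q'$ be the restriction of $Q$ to $\calC_{1/2}\cap\{|\xi-\eta|<\delta\}$. Its marginals on $B_{1/2}$ equal Lebesgue measure up to a mass $o(s^2)$.

\step{Step 4. Strong convergence of the displacement.}
Normalize $w_2$ to have mean zero on $B_{1/2}$. By Step 2 and (\ref{Ssmall}), both $w_i$ are then bounded on $B_{2/3}$. By (\ref{G}), $-w_2/s$ converges to some $w$, weakly in $H^1(B_{1/2})$ and strongly in $L^2$. Let $z=(\xi-\eta)/s$, so that $\int|z|^2dQ'\le1$. The fields $\int z\,Q'(\xi,\eta)\,d\xi$ converge weakly in $L^2(B_{1/2})$ to some $j(\eta)$ with $\|j\|_2\le1$. For $\chi\in C_c^\infty(B_{1/2})$ we have $\int(\chi(\xi)-\chi(\eta))\,dQ'=o(s^2)$. Hence ${\rm div}\,j=0$.

Let $\chi\ge0$. By (\ref{Ssmall}) and the marginal conditions,
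\begin{equation}\label{cacc}
 \int\chi(\xi)W\,dQ'=\int\chi\,(w_1+w_2)\,d\xi+\int(\chi(\xi)-\chi(\eta))\,w_2(\eta)\,dQ'+o(s^2).
\end{equation}
We divide by $s^2$. By (\ref{W}) the left hand side becomes $\frac12\int\chi\,z\cdot A_\infty z\,dQ'+o(1)$, with coefficients evaluated at $\eta$. The last integral tends to $-\int w\nabla\chi\cdot j=\int\chi\nabla w\cdot j$. For a smooth vector field $v$, the inequality $S\ge0$ gives
$$w_1(\xi)+w_2(\xi)\le W(\xi,\xi-sv(\xi))+w_2(\xi)-w_2(\xi-sv(\xi)).$$
After a change of variables in the last term, it follows that
$$\limsup s^{-2}\int\chi(w_1+w_2)\le\int\chi\big(\tfrac12v\cdot A_\infty v-v\cdot\nabla w\big).$$
Inserting this in (\ref{cacc}) and completing the square, we find
$$\limsup\ \frac12\int\chi\,(z-v)\cdot A_\infty(z-v)\,dQ'\le\int\chi\,(v-j)\cdot(A_\infty v-\nabla w).$$
Let $v\to A_\infty^{-1}\nabla w$ in $L^2$. We conclude that $j=A_\infty^{-1}\nabla w$ and $\int\chi|z-j|^2dQ'\to0$.

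\step{Step 5. Conclusion.}
The function $w$ solves ${\rm div}(A_\infty^{-1}\nabla w)=0$. By interior estimates $\|j\|_{C^1(B_{1/4})}\le C_1$, with $C_1$ depending only on the chart. Take $b'=b-\sigma j(0)$. The new cross lies in $\calC_{2\theta}$. By (\ref{long}) and Step 4,
$$\sigma^{-2}E(\theta r,b')\le\theta^{-3}\int_{\calC_{2\theta}}|z-j(0)|^2dQ'+o(1)\le CC_1^2\theta^2+o(1)$$
with a numerical constant $C$. For $\theta$ with $CC_1^2\theta^2<1$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:width}]
Fix $r_1\le r_0/4$ with $C_1^2r_1^2\le\eps/2$. Since $\int V\,dP\le C\hbar$, we can choose $K\ge2/\eps$ such that $E(r_1,0)\le\sigma^2:=K\hbar$ for all $a$. Lemma \ref{L:step} gives inductively $b_k$ with
$$E(\theta^kr_1,b_k)\le\sigma^2,\qquad|b_k-b_{k-1}|\le C_1\sigma,\qquad b_0=0 .$$
Its last hypothesis holds because $\theta^kr_1|b_k|\le C_1r_1\sigma$. We stop at the first $k$ with $\theta^kr_1<\sigma/\sqrt\eps$, and let $b(a)=b_k$. Given $R$, there is $n$ independent of $\hbar$ and $a$ such that $\calC(a,b_k,R\sh)\subset\calC(a,b_{k-n},\theta^{k-n}r_1)$. This cross has mass at most $C_R\hbar^{3/2}$. The assertion follows from $|z|\le r+H_r(z)/r$.
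\end{proof}

\subsection{Absence of bottlenecks}

Consider the cells
$$Y_R(a)=\{|\xi-a|<R\sh,\ |\eta-a-b(a)|<R\sh\}.$$
We identify them with $B_R\times B_R$ by translating and dilating by $\hbar^{-1/2}$.

\begin{proposition}\label{P:cell}
There is $R_0$ such that for each fixed $R\ge R_0$, the function $\phi=\log(\hbar^{3/4}\psi)$ on the rescaled cell $Y_R(a)$ is bounded in $H^1(B_R\times B_R)$, uniformly in $a$ and $\hbar$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{L:cyc} with $n=2$. For $\zeta_1$ we take a cut-off function of $x$ alone, equal to $1$ on $\{|\xi-a|<R\sh\}$ and supported in the doubled ball. For $\zeta_2$ we take the analogous function of $y$ alone, centred at $\eta=a+b(a)$. The marginals $\mu_1=\zeta_1^2\mu/m_1$ and $\nu_2=\zeta_2^2\mu/m_2$ are explicit. The masses $m_k$ are of order $\hbar^{3/2}$, and $\ell_1$, $\ell_2$, $\|\nabla\sqrt{\mu_1}\|_2^2$ and $\|\nabla\sqrt{\nu_2}\|_2^2$ are at most $C/\hbar$.

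Let $(x,y)$ and $(x',y')$ be independent with laws $\psi_1^2$ and $\psi_2^2$, and let $(x_a,y_a)$ be the centre of the cell. The right hand side in Lemma \ref{L:cyc} is at most
$$C\,\mathbb E\,|x-x'||y-y'|\le C_R\big(\sh+\mathbb E|x'-x_a|\big)\big(\sh+\mathbb E|y-y_a|\big)\le C_R\hbar .$$
Here we used Proposition \ref{P:width} inside the chart, and (\ref{conc}) with the second moment of $\mu$ outside it. Hence $\calD[g_2]+\delta_1+\delta_2'\le C_R/\hbar$.

The function $g_2=\sqrt{\mu_1}\otimes\sqrt{\nu_2}$ is of order $\hbar^{-3/2}$ on the cell. So the bound on $\calD[g_2]$ shows that $\nabla\phi$ is bounded in $L^2$. The bounds on $\delta_1$ and $\delta_2'$ show that $e^\phi$ is bounded in $H^1$, hence in $L^3$. By Proposition \ref{P:width} and Markov's inequality, $Y_{R_0}(a)$ contains half of the mass of $\{|\xi-a|<\sh\}$ if $R_0$ is large. Thus $\int e^{2\phi}\ge1/C$. It follows that $|\phi|\le C_R$ on a set of measure at least $1/C_R$, and Poincar\'e's inequality completes the proof.
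\end{proof}

For the exact constant in Theorem \ref{T:spin} we also need that $\psi$ varies along $\Sigma$ more slowly than across it. Let $X_i=\partial_{\xi_i}+\partial_{\eta_i}$, $i=1,2,3$. On $\Sigma$ these fields form a tangent frame.

\begin{lemma}\label{L:tan}
We have $\int_{B_{r_0}\times B_{r_0}}|X_i\psi|^2\le C\hbar^{-1/2}$.
\end{lemma}

\begin{proof}
Take a smooth divergence-free field with compact support in $B_{2r_0}$ which equals the $i$-th unit vector on $B_{r_0}$. Let its flow act on $x$ through $\xi$ and on $y$ through $\eta$, and trivially outside the charts. This defines a flow $\Lambda_t$ on $\R^6$, with generator $X$, which preserves $\Sigma$ and preserves $\mu$ in each variable. So $\psi^t=(\det D\Lambda_t)^{1/2}\,\psi\circ\Lambda_t$ is admissible.

After a change of variables, $\|\nabla\psi^t\|_2^2$ is a quadratic form in $(\psi,\nabla\psi)$ whose coefficients have bounded $t$-derivatives. Moreover $|\partial_t^2(V\circ\Lambda_t)|\le CV$ for $|t|\le1$. Near $\Sigma$ this holds because $V\circ\Lambda_t$ vanishes there to second order for all $t$, and elsewhere it follows from (\ref{away}). Therefore
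$$\calE[\psi^t]+\calE[\psi^{-t}]-2e_\hbar\le Ct^2(e_\hbar+\hbar^2)\le Ct^2\hbar ,$$
and (\ref{gs}) gives $\calD[\psi^t]\le Ct^2/\hbar$. The generator $L=X+\frac12{\rm div}X$ of $\psi\mapsto\psi^t$ is skew-symmetric. Hence, as $t\downarrow0$,
$$2t\|L\psi\|_2^2+o(t)=2\langle\psi^t,L\psi\rangle=\int(\psi^tX\psi-\psi X\psi^t)\le C\,\calD[\psi^t]^{1/2}\le Ct\,\hbar^{-1/2}.\qedhere$$
\end{proof}

\subsection{Compactness and lower semicontinuity}

Let $B'=B_{r_0/8}$.

\begin{proposition}\label{P:lsc}
Let $\Psi=\Psi_\hbar$ be admissible, with values in $\calH$, and suppose $\calE[\Psi]\le e_\hbar+C\hbar^2$ along a sequence $\hbar\to0$. Put $U=\Psi/\psi$.
\begin{itemize}
\item[(a)] There are functions $\bar U(\xi)$, bounded in $H^1(B';\calH)$, with
$$\int_{B'}|\nabla\bar U|^2\le C\,\calD[\Psi],\qquad\int_{\{\xi\in B'\}}|\Psi-\bar U\psi|^2\,dx\,dy\to0 .$$
\item[(b)] If $\dim\calH<\infty$ and $\bar U\rightharpoonup\Phi$ in $H^1(B')$, then for every open $O\subset B'$,
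$$\liminf\int_{\{\xi\in O\}}|\nabla U|^2dP\ge\int_{\{\xi\in O\}}|\nabla_\Sigma\Phi|^2d\gamma .$$
\end{itemize}
\end{proposition}

\begin{proof}
By (\ref{gs}), $\int|\nabla U|^2dP=\calD[\Psi]\le C$. For lattice points $a\in\sh\,\Z^3\cap B_{r_0/4}$ put
$$D_R(a)=\hbar^{-3/2}\int_{Y_R(a)}|\nabla U|^2dP,\qquad\mbox{so that}\qquad\hbar^{3/2}\sum_aD_R(a)\le C_R\,\calD[\Psi].$$

\step{Step 1. A Poincar\'e inequality in measure.}
In a rescaled cell, for almost every pair of points $p,p'$,
$$|U(p)-U(p')|^2\le C_R\exp\Big(2|\phi(p)|+2\int_{[p,p']}|\nabla\phi|\Big)\int_{[p,p']}e^{2\phi}|\nabla U|^2 .$$
Averaged over $p$ and $p'$, the exponent is bounded by Proposition \ref{P:cell}, and the last integral is at most $C_R\hbar D_R(a)$. By Markov's inequality and Fubini's theorem, for each $\delta>0$ there is $U_a\in\calH$ with
\begin{equation}\label{poinc}
 |U-U_a|^2\le C_{R,\delta}\,\hbar\,D_R(a)\quad\mbox{on $Y_R(a)$, outside a set of relative measure }\delta .
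\end{equation}
We fix $U_a$ as the value obtained for $R=R_0$ and $\delta=\frac12$. It serves for all $R\ge R_0$ and all $\delta$, because for small $\delta$ the two good sets intersect.

For vertices $a,a'$ of the same lattice cube, Proposition \ref{P:width} gives $|b(a)-b(a')|\le C\sh$. So $Y_{R_0}(a')\subset Y_{R_1}(a)$ for a fixed $R_1$, and (\ref{poinc}) yields $|U_a-U_{a'}|^2\le C\hbar D_{R_1}(a)$. Let $\bar U$ be the multilinear interpolation of the $U_a$. Then $\int_{B'}|\nabla\bar U|^2\le C\calD[\Psi]$.

\step{Step 2. $U-\bar U$ is of order $\sh$.}
Let $N_L=\{\xi\in B',\ |U-\bar U|>L\sh\}\subset\R^6$. We claim that
\begin{equation}\label{tight}
 \lim_{L\to\infty}\limsup_{\hbar\to0}\int_{N_L}|\Xi|^2=0\qquad\mbox{for $\Xi=\psi$ and for }\Xi=\Psi .
\end{equation}
Both functions have first marginal $d\xi$ and satisfy $\calE[\Xi]\le C\hbar$. Let $a$ be the lattice point nearest to $\xi$. Proposition \ref{P:width} and $\int|\xi-\eta|^2dQ\le C\hbar$ give $\hbar^{3/2}\sum_a|b(a)|\le C\sh$. Together with $\int V|\Xi|^2\le C\hbar$, this shows that the point lies in $Y_R(a)$, except on a set of $|\Xi|^2$-mass $C/R+o(1)$. Except on a further mass $\delta$, we have $D_R(a)\le C_R/\delta$.

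For $L$ large, depending on $R\ge R_1$ and $\delta$, the remaining part $N$ of $N_L$ lies in the exceptional sets of (\ref{poinc}). So its Lebesgue measure is at most $C_R\delta\hbar^{3/2}$. Its fibres $N_x$ have measure at most $\sqrt\delta\,\hbar^{3/2}$, except for $x$ in a set of measure $C_R\sqrt\delta$. By H\"older's and Sobolev's inequalities,
$$\int_{N_x}|\Xi|^2dy\le C|N_x|^{2/3}\int|\nabla_y\Xi|^2dy .$$
Hence $\int_N|\Xi|^2\le C\delta^{1/3}+C_R\sqrt\delta$. Letting $\delta\to0$ and then $R\to\infty$ proves (\ref{tight}).

Since $\int|U|^2dP=1$, (\ref{tight}) shows that $\bar U$ is bounded on half of $B'$, hence bounded in $H^1(B')$. In particular $|\bar U|^2$ is uniformly integrable. Splitting the integral of $|\Psi-\bar U\psi|^2$ into $N_L$ and its complement gives (a).

\step{Step 3. Proof of (b).}
We may treat each component separately. Let $\chi\in C_c^\infty(O\times B')$. We claim that
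\begin{equation}\label{weak}
 \int\chi\,X_iU\,dP\to\int\chi(\xi,\xi)\,\partial_i\Phi\,d\xi .
\end{equation}
With $\bar U$ in place of $U$ this holds, because the first marginal of $P$ is $d\xi$ and $\chi(\xi,\eta)-\chi(\xi,\xi)\to0$ in $L^2(P)$. Let $\tau$ be the truncation of $U-\bar U$ at the levels $\pm L\sh$. Integrating by parts and using Lemma \ref{L:tan},
$$\Big|\int\chi\,(X_i\tau)\,\psi^2\Big|\le CL\sh\,(1+\hbar^{-1/4})\to0 .$$
The integrals of $\chi X_i\tau$ and $\chi X_i(U-\bar U)$ against $P$ differ by at most $CP(N_L)^{1/2}$. So (\ref{weak}) follows from (\ref{tight}).

Finally, for $\chi_1,\chi_2,\chi_3\in C_c^\infty(O\times B')$ we have pointwise $|\nabla U|^2\ge2\sum\chi_iX_iU-|\sum\chi_iX_i|^2$, with the Euclidean norm of $\R^6$. We integrate against $P$, pass to the limit, and take the supremum over the $\chi_i$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{T:spin}]
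The remaining steps are as follows.
\begin{itemize}
\item Modify $\psi$ near the diagonal, so as to restore the Coulomb singularity.
\item Multiply it by an odd map of modulus one, which leaves the density unchanged.
\item Use Proposition \ref{P:lsc} to show that no triplet does better.
\end{itemize}

\step{Step 1. Restoring the singularity.}
Let $\zeta^2+\bar\zeta^2=1$ be smooth functions of $|x-y|$, with $\bar\zeta=0$ for $|x-y|\le r_*$ and $\zeta=0$ for $|x-y|\ge2r_*$. Let $\mu'$ and $\mu''$ be the marginals of $\zeta^2P$ and $\bar\zeta^2P$. By (\ref{conc}), the mass $m$ of $\mu'$ is $O(\hbar^3)$. Define $\tilde\psi\ge0$ by
$$\tilde\psi^2=\frac{1-2m}{1-m}\,\bar\zeta^2\psi^2+\frac{\mu'\otimes\mu''+\mu''\otimes\mu'}{1-m}.$$
This function is symmetric and admissible. By the Hoffmann-Ostenhof inequality and (\ref{conc}),
$$\|\nabla\tilde\psi\|_2^2\le\|\nabla(\zeta\psi)\|_2^2+\|\nabla(\bar\zeta\psi)\|_2^2\le\|\nabla\psi\|_2^2+O(\hbar^3).$$
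By Hardy's inequality $\sup_x\int|x-y|^{-2}d\mu(y)<\infty$. So the product terms contribute $O(m)$ to the integral of $1+|x-y|^{-2}$. Hence the energy (\ref{energy}) of $\tilde\psi$ is $E_{OT}[\rho]+e_\hbar+O(\hbar^3)$, and
\begin{equation}\label{F0}
 F^0_\hbar[\rho]=E_{OT}[\rho]+e_\hbar+O(\hbar^3).
\end{equation}
Moreover $\int f\tilde\psi^2\to\int f\,d\gamma$ for every $f$ which is continuous off the diagonal and satisfies $|f|\le C(1+|x-y|^{-2})$.

\step{Step 2. Upper bound.}
Let $\Phi\in H^1_{loc}(\Omega;S^5)$ be odd, with $\calI[\Phi]<\infty$. There are $\chi_n\in C_c^\infty(\R^3\setminus Z)$ with $0\le\chi_n\le1$, $\chi_n\to1$ a.e.\ and $\int|\nabla\chi_n|^2d\mu\to0$. The maps $\chi_n(x)\chi_n(T(x))\Phi(x)$ are odd, have compact support in $\Omega$, and converge to $\Phi$ in energy. We mollify them, extend them to $\R^6$ with vanishing normal derivatives on $\Sigma$, and antisymmetrize. This gives antisymmetric $\Phi_n\in C_c^\infty(\R^6;\R^6)$ with $\Phi_n\to\Phi$ $\gamma$-a.e.\ and $|\nabla\Phi_n|\to|\nabla_\Sigma\Phi|$ in $L^2(\gamma)$.

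Let $\Gamma$ be uniformly distributed in the ball of radius $\eps<1$ in the space of real $6\times3$ matrices, and put
$$\Psi_\Gamma=\tilde\psi\;\frac{\Phi_n+\Gamma\omega}{|\Phi_n+\Gamma\omega|},\qquad\omega=\frac{x-y}{|x-y|}.$$
By Sard's theorem, for almost every $\Gamma$ the denominator has only isolated zeros off the diagonal. The vector $\Gamma\omega$ has a bounded density in $\R^6$ which does not depend on $\omega$. So $k(z)=\mathbb E|z+\Gamma\omega|^{-2}$ is bounded and continuous, and $k\le(1-\eps)^{-2}$ on $S^5$. Since the second factor of $\Psi_\Gamma$ has modulus one,
$$\mathbb E\,\|\nabla\Psi_\Gamma\|_2^2\le\|\nabla\tilde\psi\|_2^2+\int\big(|\nabla\Phi_n|+\eps|\nabla\omega|\big)^2k(\Phi_n)\,\tilde\psi^2 .$$
Thus almost every $\Psi_\Gamma$ is an admissible triplet, and by Step 1
$$\limsup_{\hbar\to0}\hbar^{-2}(F^1_\hbar-F^0_\hbar)\le\frac12\int\big(|\nabla\Phi_n|+\eps|\nabla\omega|\big)^2k(\Phi_n)\,d\gamma .$$
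Letting $n\to\infty$ and then $\eps\to0$ bounds the left hand side by $\calI[\Phi]$, hence by $\kappa[\rho]$.

\step{Step 3. Lower bound.}
Let $\Psi_\hbar$ be antisymmetric and admissible, with values in $\R^n$, and with energy (\ref{energy}) at most $F^0_\hbar+(K+o(1))\hbar^2$ along a sequence $\hbar\to0$. By (\ref{F0}) and (\ref{gs}), Proposition \ref{P:lsc} applies and $\limsup\frac12\calD[\Psi_\hbar]\le K$. Cover $\Omega$ by countably many sets $\Theta^{-1}(B')$. Along a diagonal subsequence we obtain $\Phi\in H^1_{loc}(\Omega;\R^n)$ such that $\Psi_\hbar-\Phi(x)\psi_\hbar\to0$ in $L^2$, locally in $x\in\Omega$. Since $|\Psi_\hbar|^2$ and $\psi_\hbar^2$ have the same first marginal, $|\Phi|=1$, and the convergence holds in $L^2(\R^6)$.

Exchanging $x$ and $y$ gives $\int|\Phi(x)+\Phi(y)|^2dP\to0$. The marginals of $P$ are fixed, so we may approximate $\Phi$ in $L^2(\mu)$ by bounded continuous maps and let $P\to\gamma$. It follows that $\Phi$ is odd. Proposition \ref{P:lsc}(b), applied to disjoint open sets which exhaust $\Omega$ up to a null set, gives $\calI[\Phi]\le K$.

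With $n=6$, this and Step 2 prove (a), and show that $\kappa[\rho]$ is attained. If $\kappa[\rho]$ were zero, a minimizer would be constant on the connected set $\Omega$, and could not be odd.

\step{Step 4. Proof of (b).}
Otherwise there are antisymmetric admissible $\Psi_\hbar$ with values in $\ell^2$ and $\calE[\Psi_\hbar]\le e_\hbar+o(\hbar^2)$ along a sequence. Then $\calD[\Psi_\hbar]\to0$. By Proposition \ref{P:lsc}(a), on each chart $\bar U$ is within $o(1)$ of a bounded constant in $L^2$. The constants of overlapping charts differ by $o(1)$. Since $\Omega$ is connected and the marginals are fixed, $\|\Psi_\hbar-v_\hbar\psi_\hbar\|_2\to0$ for some $v_\hbar\in\ell^2$. But $\Psi_\hbar$ has norm one and is orthogonal to the symmetric function $v_\hbar\psi_\hbar$.

\step{Step 5. Proof of (c).}
Otherwise Step 3 with $n=2$ produces an odd $\Phi\in H^1_{loc}(\Omega;S^1)$. Since $\Omega$ is simply connected, $\Phi=e^{i\vartheta}$ with a real function $\vartheta\in H^1_{loc}(\Omega)$ \cite{BZ88}. The function $\vartheta\circ T-\vartheta$ belongs to $H^1_{loc}$ and takes values in $\pi+2\pi\Z$, so it is a nonzero constant. But it changes sign under composition with $T$. This contradiction completes the proof.
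\end{proof}

\begin{thebibliography}{FHHS02}
\small

\bibitem[BGN22]{BGN22} E.~Bernton, P.~Ghosal, M.~Nutz, Entropic optimal transport: geometry and large deviations, Duke Math. J. 171 (2022).

\bibitem[BZ88]{BZ88} F.~Bethuel, X.~Zheng, Density of smooth functions between two manifolds in Sobolev spaces, J. Funct. Anal. 80 (1988), 60--75.

\bibitem[BD17]{BD17} U.~Bindini, L.~De Pascale, Optimal transport with Coulomb cost and the semiclassical limit of density functional theory, J. \'Ec. polytech. Math. 4 (2017), 909--934.

\bibitem[BCD18]{BCD18} G.~Buttazzo, T.~Champion, L.~De Pascale, Continuity and estimates for multimarginal optimal transportation problems with singular costs, Appl. Math. Optim. 78 (2018), 185--200.

\bibitem[BDG12]{BDG12} G.~Buttazzo, L.~De Pascale, P.~Gori-Giorgi, Optimal-transport formulation of electronic density-functional theory, Phys. Rev. A 85 (2012), 062502.

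\bibitem[CDS21]{CDS21} M.~Colombo, S.~Di Marino, F.~Stra, First order expansion in the semiclassical limit of the Levy-Lieb functional, arXiv:2106.06282.

\bibitem[CFK13]{CFK13} C.~Cotar, G.~Friesecke, C.~Kl\"uppelberg, Density functional theory and optimal transportation with Coulomb cost, Comm. Pure Appl. Math. 66 (2013), 548--599.

\bibitem[CFK18]{CFK18} C.~Cotar, G.~Friesecke, C.~Kl\"uppelberg, Smoothing of transport plans with fixed marginals and rigorous semiclassical limit of the Hohenberg-Kohn functional, Arch. Ration. Mech. Anal. 228 (2018), 891--922.

\bibitem[DP15]{DP15} L.~De Pascale, Optimal transport with Coulomb cost. Approximation and duality, ESAIM Math. Model. Numer. Anal. 49 (2015), 1643--1657.

\bibitem[FHHS02]{FHHS02} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, T.~{\O}stergaard S{\o}rensen, The electron density is smooth away from the nuclei, Comm. Math. Phys. 228 (2002), 401--415.

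\bibitem[FGG22]{FGG22} G.~Friesecke, A.~Gerolin, P.~Gori-Giorgi, The strong-interaction limit of density functional theory, arXiv:2202.09760.

\bibitem[FR25]{FR25} G.~Friesecke, T.~Ried, Partial regularity of optimal transport with Coulomb cost, arXiv:2508.01756.

\bibitem[GO20]{GO20} M.~Goldman, F.~Otto, A variational proof of partial regularity for optimal transportation maps, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 1209--1233.

\bibitem[GSV09]{GSV09} P.~Gori-Giorgi, M.~Seidl, G.~Vignale, Density-functional theory for strongly interacting electrons, Phys. Rev. Lett. 103 (2009), 166402.

\bibitem[GVS09]{GVS09} P.~Gori-Giorgi, G.~Vignale, M.~Seidl, Electronic zero-point oscillations in the strong-interaction limit of density functional theory, J. Chem. Theory Comput. 5 (2009), 743--753.

\bibitem[Gr17]{Gr17} J.~Grossi, D.~P.~Kooi, K.~J.~H.~Giesbertz, M.~Seidl, A.~J.~Cohen, P.~Mori-S\'anchez, P.~Gori-Giorgi, Fermionic statistics in the strongly correlated limit of density functional theory, J. Chem. Theory Comput. 13 (2017), 6089--6100.

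\bibitem[HKL86]{HKL86} R.~Hardt, D.~Kinderlehrer, F.-H.~Lin, Existence and partial regularity of static liquid crystal configurations, Comm. Math. Phys. 105 (1986), 547--570.

\bibitem[HO77]{HO77} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules, Phys. Rev. A 16 (1977), 1782--1785.

\bibitem[KM10]{KM10} Y.-H.~Kim, R.~J.~McCann, Continuity, curvature, and the general covariance of optimal transportation, J. Eur. Math. Soc. 12 (2010), 1009--1040.

\bibitem[Le18]{Le18} M.~Lewin, Semi-classical limit of the Levy-Lieb functional in density functional theory, C. R. Math. 356 (2018), 449--455.

\bibitem[Li83]{Li83} E.~H.~Lieb, Density functionals for Coulomb systems, Int. J. Quantum Chem. 24 (1983), 243--277.

\bibitem[LTW10]{LTW10} J.~Liu, N.~S.~Trudinger, X.-J.~Wang, Interior $C^{2,\alpha}$ regularity for potential functions in optimal transportation, Comm. Partial Differential Equations 35 (2010), 165--184.

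\bibitem[Lo09]{Lo09} G.~Loeper, On the regularity of solutions of optimal transportation problems, Acta Math. 202 (2009), 241--283.

\bibitem[Lo11]{Lo11} G.~Loeper, Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna, Arch. Ration. Mech. Anal. 199 (2011), 269--289.

\bibitem[MTW05]{MTW05} X.-N.~Ma, N.~S.~Trudinger, X.-J.~Wang, Regularity of potential functions of the optimal transportation problem, Arch. Ration. Mech. Anal. 177 (2005), 151--183.

\bibitem[OA26]{OA26} OpenAI, A counterexample to the Monge ansatz for the three-marginal Coulomb cost, preprint (2026), github.com/openai/math.

\bibitem[OPR21]{OPR21} F.~Otto, M.~Prod'homme, T.~Ried, Variational approach to regularity of optimal transport maps: general cost functions, Ann. PDE 7 (2021).

\bibitem[Ru96]{Ru96} L.~R\"uschendorf, On $c$-optimal random variables, Statist. Probab. Lett. 27 (1996), 267--270.

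\bibitem[Se99]{Se99} M.~Seidl, Strong-interaction limit of density-functional theory, Phys. Rev. A 60 (1999), 4387--4395.

\bibitem[Ta93]{Ta93} M.~Taut, Two electrons in an external oscillator potential: particular analytic solutions of a Coulomb correlation problem, Phys. Rev. A 48 (1993), 3561--3566.

\bibitem[TW09a]{TW09a} N.~S.~Trudinger, X.-J.~Wang, On the second boundary value problem for Monge-Amp\`ere type equations and optimal transportation, Ann. Sc. Norm. Super. Pisa Cl. Sci. 8 (2009), 143--174.

\bibitem[TW09b]{TW09b} N.~S.~Trudinger, X.-J.~Wang, On strict convexity and continuous differentiability of potential functions in optimal transportation, Arch. Ration. Mech. Anal. 192 (2009), 403--418.

\end{thebibliography}

\end{document}
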